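\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\title[A Calabi--Yau ball quotient]{On a compact ball quotient with trivial
canonical bundle and a Calabi--Yau threefold with fundamental group of order 13}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{tm}{Theorem}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pr}{\mathbb{P}^1}
\newcommand{\B}{\mathbb{B}}
\newcommand{\z}{\zeta}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\bG}{\overline{\Gamma}}

\begin{document}

\begin{abstract}
We determine the quotient of the 3-dimensional complex ball by the
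congruence subgroup of level $1-\z$ of a co-compact unitary group over
$\Z[\z]$, where $\z$ is a primitive fifth root of unity. The corresponding
quotient in dimension 2 is the Del Pezzo surface which parametrizes the
pentagonal curves of genus 6.

We prove that the 3-dimensional quotient is a smooth rigid Calabi--Yau
threefold, and that it is a small resolution of a hypersurface defined by two of
Koike's theta constants. The simple group $\mathrm{PSL}_2(\F_{25})$ acts on it,
and the elements of order 13 have no fixed point. This gives a Calabi--Yau
threefold with fundamental group $\Z/13\Z$ and Hodge numbers $(4,0)$.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}
Let $\z=\exp(2\pi\sqrt{-1}/5)$, and let $\cL_n$ be the free $\Z[\z]$-module with
basis $e_1,\dots,e_n,e$ and with the Hermitian form
\[
 h=\mathrm{diag}\Bigl(1,\dots,1,\frac{1-\sqrt5}{2}\Bigr).
\]
The negative lines in $\cL_n\otimes_{\Z[\z]}\C$ form a ball $\B_n$. Set
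\[
 \Gamma_n=\mathrm{U}(\cL_n),\qquad
 \Gamma_n(1-\z)=\{g\in\Gamma_n \ :\ g\equiv I \bmod 1-\z\}.
\]
The conjugate of $h$ under $\z\mapsto\z^2$ is definite, so these groups are
discrete. A bar will denote their images in $\mathrm{PU}(n,1)$. A \emph{root} is
a vector $r\in\cL_n$ with $h(r,r)=1$. It defines a reflection
\[
 \mathrm{R}_r(x)=x-(1-\z)h(x,r)r
\]
of order 5 in $\Gamma_n(1-\z)$, whose fixed locus in $\B_n$ is the
\emph{mirror} of $r$.

For $n=2$ the group $\Gamma_2(1-\z)$ is the monodromy group of the pentagonal
curves $w^5=\prod_{i=1}^5(z-\lambda_i)$. The following facts are due to
T.~Terada \cite{Te}, T.~Yamazaki and M.~Yoshida \cite{YY}, P.~Deligne and
G.~D.~Mostow \cite{DM}, and K.~Koike \cite[Theorems 3.1 and 6.1]{Ko}.
\begin{enumerate}
\item The quotient $\B_2/\Gamma_2(1-\z)$ is the configuration space $S=X(2,5)$
of five points on $\pr$. It is the Del Pezzo surface of degree 5.
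\item The map $\B_2\to S$ is the universal covering of the orbifold which has
order 5 along the ten lines of $S$. The group $\Gamma_2$ permutes these lines
transitively. Hence their preimage is the union of the mirrors, and $\Gamma_2$
is transitive on the mirrors.
\item The inverse of the period map is given by the fifth powers of twelve theta
constants $\Theta_{(a_1,a_2,a_3)}$ on $\B_2$.
\end{enumerate}

In this article we determine the quotient for $n=3$. It is a smooth, simply
connected threefold with trivial canonical bundle (Theorem \ref{main}). The
group $\bG_3/\bG_3(1-\z)$ acts on it and contains $\mathrm{PSL}_2(\F_{25})$.
This finite group has elements of order 13 and $\bG_3$ has none, so we obtain
\begin{quote}
\emph{a smooth projective Calabi--Yau threefold whose fundamental group is cyclic
of order $13$} (Theorem \ref{thirteen}).
\end{quote}

Finite fundamental groups of Calabi--Yau threefolds have been searched for
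extensively. Free actions were classified on fibre products of rational elliptic
surfaces by V.~Bouchard and R.~Donagi \cite{BD}, and on complete intersections
(for actions induced from the ambient space) by V.~Braun \cite{Br}. They were
studied on hypersurfaces in products of Del Pezzo surfaces by G.~Bini and
F.~Favale \cite{BF}. See also \cite{BH} and the surveys \cite{Da}, \cite{CCM}.
We know of no earlier example in which a prime larger than 7 divides the order
of the group.

The birational class of our threefold is well known: it is that of C.~Schoen's
self fibre product of the elliptic modular surface of level 5 \cite{Sc}. What is
new is the particular model, its identification with $\B_3/\Gamma_3(1-\z)$, and
the resulting symmetry, which does not preserve Schoen's fibration. E.~Freitag
and R.~Salvati Manni \cite{FS} found non-compact ball quotients which are
birational to Calabi--Yau threefolds. The closest result on uniformization is due
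to B.~Deroin and J.~March\'e \cite{DeM}. They showed that compactifications of
$\mathcal{M}_{1,2}$ and $\mathcal{M}_{1,3}$ are ball quotient orbifolds, with
holonomy the Fibonacci representations over $\Q(\z)$. Our threefold is
birational to a finite cover of $\mathcal{M}_{1,3}$, and we expect the two
3-dimensional orbifolds to be commensurable, but we do not use this. The method
of recognizing a ball quotient from the Chern numbers of a branched covering is
that of F.~Hirzebruch \cite{Hi}.

We begin with the algebraic variety and find the group afterwards.

Section 1. We study a pencil on $S$ spanned by two pentagons of lines.

Section 2. From this pencil we construct a Calabi--Yau threefold $X$ which
contains 65 copies of $S$.

Section 3. We show that $X$ is a quotient of $\B_3$, branched along these
surfaces.

Section 4. We prove that the uniformizing group is $\bG_3(1-\z)$.

In Section 5 we state the main theorems. We also express the equation of $X$ by
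theta constants, and we compute the dimensions of the spaces of automorphic forms
for $\Gamma_3(1-\z)$.

\section{A pencil on the configuration space $X(2,5)$}
We use the notation of \cite[Section 1]{Ko}, with indices in $\Z/5\Z$. The line
$L(ij)\subset S$ is the locus $\lambda_i=\lambda_j$. Two distinct lines $L(ij)$
and $L(kl)$ meet if and only if $\{i,j\}\cap\{k,l\}=\emptyset$. So there are 15
points of intersection. The sum of the ten lines belongs to $|-2K_S|$. Consider
the anti-canonical sections
\[
 a=J(12345)=\prod_i(\lambda_i-\lambda_{i+1}),\qquad
 b=J(13524)=\prod_i(\lambda_i-\lambda_{i+2}).
\]
Their divisors are
\[
 A=\sum_i A_i,\quad A_i=L(i-2,i+2),\qquad
 B=\sum_i B_i,\quad B_i=L(i-1,i+1).
\]
Each of $A$ and $B$ is a cycle of five lines, and we call its five double points
its \emph{vertices}. The two cycles meet transversally at the five points
$p_i=A_i\cap B_i$. These are the base points of the pencil defined by $t=a/b$.

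The cyclic permutation of the indices gives an automorphism $\sigma$ of order 5
with
\[
 \sigma(A_i)=A_{i+1},\qquad \sigma(B_i)=B_{i+1},\qquad t\circ\sigma=t .
\]
Set $\phi=(1+\sqrt5)/2$. It is a unit of $\Z[\z]$, and $h(e,e)=-1/\phi$.

\begin{lem}\label{pencil}
The automorphism $\sigma$ has exactly two fixed points $q_1,q_2$. The singular
members of the pencil are $A$, $B$ and two irreducible curves with one node, at
$q_1$ and $q_2$ respectively.
\end{lem}
\begin{proof}
A fixed point on a line would lie on five lines, which is impossible. At any other
fixed point the $\lambda_i$ are permuted cyclically by a projective transformation
of order 5. So the fixed points are $q_k=(\z^{ki})_i$ for $k=1,2$. We have
\[
 t(q_1)=(1+\z)^{-5}=-\phi^{-5},\qquad t(q_2)=(1+\z^2)^{-5}=\phi^5 .
\]
Since $q_k$ is an isolated fixed point, $\sigma$ has no invariant covector there.
Hence $dt$ vanishes at $q_k$.

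Blowing up the base points we obtain a relatively minimal elliptic surface
$\tilde S\to\pr$ with a section and with Euler number 12. The fibres $A$ and $B$
contribute $5+5$. The two fibres through $q_1$ and $q_2$ are singular, so each
contributes at least 1. Hence these two are of type $\mathrm{I}_1$, and there
is no other singular fibre.
\end{proof}

\section{The threefold and its sixty-five surfaces}
Let us consider the anti-canonical hypersurface
\begin{equation}\label{X0}
 X_0=\{(x,y)\in S\times S \ :\ a(x)b(y)=b(x)a(y)\}.
\end{equation}
It contains the following $25+25+5+5+5=65$ smooth surfaces:
\begin{equation}\label{list}
 A_i\times A_j,\quad B_i\times B_j,\quad p_i\times S,\quad S\times p_i,\quad
 \Delta_k=\{(x,\sigma^kx)\ :\ x\in S\}.
\end{equation}
The automorphism $1\times\sigma$ preserves $X_0$ and permutes these surfaces.

On the cone $uw'=u'w$ in $\C^4$ we shall use the planes
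\[
 P_c=\{(u',w')=c(u,w)\}\quad(c\in\pr),\qquad Q=\{u=u'=0\},\qquad Q'=\{w=w'=0\},
\]
where $P_\infty=\{u=w=0\}$. Two distinct planes $P_c$ meet only at the origin,
and so do $Q$ and $Q'$. Each $P_c$ meets $Q$ and $Q'$ in lines.

\begin{lem}\label{nodes}
The hypersurface $X_0$ has exactly $77$ singular points: the $25$ points
$(p_i,p_j)$, the $25$ pairs of vertices of $A$, the $25$ pairs of vertices of
$B$, and $(q_1,q_1)$, $(q_2,q_2)$. Near each of them there are coordinates in
which $X_0$ is $uw'=u'w$ and the following holds.
\begin{enumerate}
\item At the first $75$ points the surfaces \eqref{list} through the point are
$P_0,P_1,P_\infty,Q,Q'$. The plane $P_1$ is a graph $\Delta_k$. Each of $Q,Q'$
has the form $A_i\times A_{i+k}$ or $B_i\times B_{i+k}$ with the same $k$, and
$P_0,P_\infty$ do not have this form.
\item At the last two points they are the five graphs $\Delta_k$, and these are
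the planes $P_c$ with $c^5=1$.
\end{enumerate}
\end{lem}
\begin{proof}
If neither $x$ nor $y$ is a base point, the local equation is $t(x)=t(y)$, with
$t$ replaced by $1/t$ if necessary. It is singular exactly when $x$ and $y$ are
both critical points. If $x$ is a base point, then $a,b$ are local coordinates at
$x$, and \eqref{X0} is singular exactly when $y$ is also a base point. With Lemma
\ref{pencil} this gives the list.

Applying a power of $1\times\sigma$ we may assume that the point is $(z,z)$. We
use the same coordinates on the two factors, with primes on the second.

If $z=p_i$, take $(u,w)=(a,b)$ in a local trivialization. Then
$A_i\times A_i=Q$, $B_i\times B_i=Q'$, $S\times p_i=P_0$, $p_i\times S=P_\infty$
and $\Delta_0=P_1$.

If $z=A_i\cap A_j$, write $t=uv$, where $u$ and $v$ are equations of $A_i$ and
$A_j$. The equation of $X_0$ is $uv=u'v'$. Put $w=v'$ and $w'=v$. Then
$A_i\times A_i=Q$, $A_j\times A_j=Q'$, $A_j\times A_i=P_0$,
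$A_i\times A_j=P_\infty$ and $\Delta_0=P_1$. The vertices of $B$ are treated in
the same way.

If $z=q_k$, both branches of the nodal curve are $\sigma$-invariant, because
$\sigma$ has odd order. Choose equations $u,v$ for them which are eigenfunctions
of $\sigma$. Then $(t-t(z))/uv$ is an eigenfunction which does not vanish at $z$,
so it is invariant and can be absorbed in $u$. Thus $t-t(z)=uv$ and
$\sigma(u,v)=(\xi u,\xi^{-1}v)$ with $\xi^5=1$, $\xi\ne1$. With $w=v'$ and $w'=v$
we get $\Delta_l=P_{\xi^l}$.
\end{proof}

\begin{defin}
Let $\nu:X\to X_0$ be the small resolution which is given near each of the $77$
nodes by the graph of the function $c=u'/u=w'/w$. Let $D$ be the sum of the
strict transforms of the $65$ surfaces \eqref{list}.
\end{defin}

Above a node, $X$ is covered by two charts with coordinates $(u,w,c)$ and
$(u',w',1/c)$. In the first one the exceptional curve $E$ and the strict
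transforms are
\begin{equation}\label{chart}
 E=\{u=w=0\},\quad P_{c_0}=\{c=c_0\},\quad Q=\{u=0\},\quad Q'=\{w=0\},
\end{equation}
and the second one is symmetric. So the planes $P_c$ are unchanged, become
disjoint, and meet $E$ transversally. The planes $Q$ and $Q'$ are blown up at the
origin, and they meet along $E$.

\begin{prop}\label{CY}
The threefold $X$ is smooth, projective and simply connected. We have
$K_X\cong\cO_X$, $\HH^1(X,\cO_X)=\HH^2(X,\cO_X)=0$, and the Euler number of $X$
is $104$.
\end{prop}
\begin{proof}
The strict transform of $\sum_k\Delta_k$ has positive degree on every exceptional
curve. So it is $\nu$-ample, and $X$ is projective. The divisor $X_0$ is ample in
$S\times S$, hence simply connected by the Lefschetz theorem. A small resolution
of nodes does not change the fundamental group.

By adjunction $X_0$ has trivial canonical sheaf. The sequence
\[
 0\to K_{S\times S}\to\cO_{S\times S}\to\cO_{X_0}\to0
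\]
gives $\HH^1(\cO_{X_0})=\HH^2(\cO_{X_0})=0$. These properties pass to $X$, because
$\nu$ is small and nodes are rational singularities.

By Lemma \ref{pencil} the fibre product $\tilde S\times_{\pr}\tilde S$ has Euler
number $5^2+5^2+1+1=52$. Its map to $X_0$ contracts a rational curve to each
$(p_i,p_j)$ and is bijective elsewhere. So the Euler number of $X$ is
$52-25+77=104$.
\end{proof}

\begin{prop}\label{divisor}
The divisor $D$ has simple normal crossings. Each component $T$ of $D$ is
isomorphic to $S$, and the other components cut out on $T$ the sum of its ten
lines.
\end{prop}
\begin{proof}
Above the nodes the crossings are normal by \eqref{chart}. Let $(x,y)$ be a smooth
point of $X_0$.

Suppose that neither $x$ nor $y$ is a base point. If $t(x)\ne0,\infty$, at most
one of the surfaces passes through $(x,y)$, since two graphs meet only at the
nodes $(q_k,q_k)$. Let $t(x)=0$; the case $t(x)=\infty$ is the same. One of the
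two points, say $y$, is a smooth point of $A$, lying on $A_j$. Choose coordinates
$(t,s)$ at $y$. Then $(x,s)$ is a coordinate system on $X_0$, in which
$A_i\times A_j$ is given by $x\in A_i$ and $\Delta_k$ by $s=s(\sigma^kx)$. These
surfaces cross normally.

Suppose that $x=p_i$; the case where $y$ is a base point is symmetric. Then $y$ is
not a base point, and we may assume $b(y)\ne0$. The equation is $a(x)=b(x)t(y)$,
so $(b(x),y)$ is a coordinate system. The surfaces through the point are
$p_i\times S=\{b(x)=0\}$ and the $A_i\times A_j=\{y\in A_j\}$. They cross
normally too.

By \eqref{chart}, the double curves of $D$ are the strict transforms of the curves
in which two surfaces \eqref{list} meet, together with the 75 curves
$E=Q\cap Q'$.

The surface $p_i\times S$ is a plane $P_c$ at each of its nodes, so it is
unchanged. The curves in which it meets the other surfaces are the $p_i\times A_j$
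and the $p_i\times B_j$. These are its ten lines. The same holds for
$S\times p_i$. The surface $\Delta_k$ is also unchanged. It meets
$A_i\times A_{i+k}$ and $B_i\times B_{i+k}$ along its ten lines, and it meets the
remaining surfaces only at nodes.

By symmetry it remains to consider $A_i\times A_i$. Let $z_1,z_2$ be the vertices
on $A_i$, and put $z_3=p_i$. By Lemma \ref{nodes} this surface is a plane $Q$ or
$Q'$ at the three nodes $(z_m,z_m)$. It is a plane $P_c$ at its two other nodes
$(z_1,z_2)$ and $(z_2,z_1)$. So $T$ is the blow up of $\pr\times\pr$ at three
points of the diagonal, which is the Del Pezzo surface of degree 5. Its ten lines
are the three exceptional curves and the strict transforms of the diagonal and of
the six curves $z_m\times A_i$, $A_i\times z_m$. These are exactly the double
curves on $T$. Indeed the diagonal lies on $\Delta_0$, the curve $z_3\times A_i$
lies on $p_i\times S$, and for $m=1,2$ the curve $z_m\times A_i$ lies on
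$A_l\times A_i$, where $A_l$ is the other line through $z_m$.
\end{proof}

\begin{prop}\label{ample}
We have $D|_T\sim-K_T$ for each component $T$, and $D$ is ample.
\end{prop}
\begin{proof}
Since $K_X$ is trivial, $T|_T\sim K_T$. The ten lines add $-2K_T$. This gives the
first assertion.

On $X_0$ the equation $a(x)=0$ defines the union of the $A_i\times A_j$ and the
$p_i\times S$. Its preimage in $X$ lies in $D$, and the same holds for $a(y)=0$.
The divisor $a(x)a(y)=0$ is ample on $S\times S$. So every curve which is not
contracted by $\nu$ meets $D$. The contracted curves meet the graphs.

It follows that $D\cdot C>0$ for every curve $C$, whether or not $C$ lies in $D$.
If $W$ is an irreducible surface not contained in $D$, then $D\cdot W$ is a
non-zero effective curve, so $D^2\cdot W>0$. Finally $D^2\cdot T=5$ and
$D^3=325$. The Nakai--Moishezon criterion gives the result.
\end{proof}

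\section{Chern numbers and the uniformization}
We use the orbifold form of Yau's theorem. The following statement is a special
case of \cite[Theorem A]{CGG}.

\begin{tm}[Yau; Claudon, Graf and Guenancia]\label{Yau}
Let $D=\sum D_i$ be a simple normal crossing divisor on a smooth projective
variety $X$ of dimension $n$, and let $m\ge2$. Define classes $\tilde c_k$ by
\[
 \sum_k\tilde c_k=c(X)\prod_i\frac{1+D_i/m}{1+D_i}.
\]
Suppose that $K=K_X+(1-\frac1m)D$ is ample and that
$(2(n+1)\tilde c_2-n\tilde c_1^2)\cdot K^{n-2}=0$. Then the orbifold $X$ with
order $m$ along $D$ has the ball as its universal covering.
\end{tm}

\begin{prop}\label{unif}
There is a co-compact lattice $\Pi\subset\mathrm{PU}(3,1)$ with $\B_3/\Pi\cong X$.
The projection $p:\B_3\to X$ is the universal covering of the orbifold with order
$5$ along $D$.
\end{prop}
\begin{proof}
Here $K=\frac45D$ is ample. Since $c_1(X)=0$, we have
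\[
 \tilde c_1=-\frac45D,\qquad
 \tilde c_2=c_2(X)+\frac45\sum_iD_i^2+\frac{16}{25}\sum_{i<j}D_iD_j .
\]
Let $T$ be a component of $D$. Its normal bundle is $K_T$. Each of its ten lines
has self-intersection $-1$ and degree $-1$ with respect to $K_T$, and the lines
meet in 15 points. Hence
\begin{gather}
 c_2(X)\cdot T=c_2(T)-K_T^2=7-5=2,\label{c2}\\
 \sum_iD_i^2\cdot T=5-10=-5,\qquad \sum_{i<j}D_iD_j\cdot T=-10+15=5 .\notag
\end{gather}
Therefore
\[
 \tilde c_2\cdot T=2-4+\frac{16}5=\frac65,\qquad
 \tilde c_1^2\cdot T=\frac{16}{25}\cdot5=\frac{16}5 .
\]
So $(8\tilde c_2-3\tilde c_1^2)\cdot T=0$ for every $T$. We sum over $T$ and apply
Theorem \ref{Yau}.
\end{proof}

Near a point on exactly $j$ components of $D$, the map $p$ raises the first $j$
coordinates to the fifth power. So the irreducible components of $p^{-1}(D)$ are
the fixed hyperplanes of reflections of order 5 in $\Pi$. We call them
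\emph{walls}. Two distinct walls which meet are called \emph{neighbours}. Their
reflections commute, so they are orthogonal. Conversely, orthogonal hyperplanes in
the ball always meet.

\begin{lem}\label{walls}
(1) The group $\Pi$ is generated by the reflections in the walls.\\
(2) The union of the walls is connected. The union of the mirrors in $\B_2$ is
also connected.\\
(3) For each wall $H$ there is a biholomorphic map $H\to\B_2$ which carries the
intersections of $H$ with its neighbours onto the mirrors.
\end{lem}
\begin{proof}
(1) By \cite{Ar}, the group $\pi_1(X)$ is the quotient of $\Pi$ by the subgroup
generated by the stabilizers of points. These stabilizers are generated by
reflections, and $\pi_1(X)=1$.

(2) Let $Z$ be the quotient of $\B_3$ by a torsion free subgroup of finite index in
$\Pi$. The preimage $D_Z$ of $D$ in $Z$ is ample. By the Lefschetz theorem $D_Z$ is
connected and $\pi_1(D_Z)\to\pi_1(Z)$ is surjective. So its preimage in $\B_3$ is
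connected. The same argument applies to the ten lines of $S$.

(3) Let $T=p(H)$. Since $T$ is smooth, only one wall above $T$ passes through a
given point. Hence $T$ is the quotient of $H$ by its stabilizer. By the local form
of $p$ and Proposition \ref{divisor}, the map $H\to T\cong S$ is the universal
covering of the orbifold with order 5 along the ten lines. So is $\B_2\to S$.
\end{proof}

\section{The uniformizing group and Reflections}
By a \emph{copy} of $\cL_n$ in a complex Hermitian space $W$ we mean the image of
$\cL_n$ under an isometry $\cL_n\otimes_{\Z[\z]}\C\to W$. A \emph{root line} of a
copy is a complex line spanned by one of its roots. Recall that an element of
$\Z[\z]$ of absolute value 1 is a root of unity. The orthogonal complement of a
root in $\cL_2$ is isomorphic to $\cL_1$, because $\Gamma_2$ is transitive on the
mirrors.

\begin{lem}\label{unique}
Let $M$ and $M'$ be copies of $\cL_n$ $(n\ge1)$ in $W$ with the same root lines.
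Then $M'=uM$ for some $u\in\C$ with $|u|=1$.
\end{lem}
\begin{proof}
The vectors $r_0=e_1$ and $r_i=\phi(e_i+e)$, $1\le i\le n$, are roots, and they
form a basis of $M$. We have $h(r_0,r_1)=\phi$, and $h(r_i,r_1)=-\phi$ for
$i\ge2$. Choose $u_i$ such that $u_ir_i$ is a root of $M'$. Since $\phi$ is a unit,
$u_i\bar u_1$ belongs to $\Z[\z]$, so it is a root of unity. Hence
$u_1M\subset M'$. As $u_1M$ is self-dual and $M'$ is integral, they are equal.
\end{proof}

Let $V=\C^{3,1}$. A wall $H$ corresponds to a hyperplane $V_H\subset V$, with a
positive normal line $\ell_H$. A biholomorphic map of balls is induced by a linear
isometry. So by Lemma \ref{walls} (3) there is a copy $M_H$ of $\cL_2$ in $V_H$
whose root lines are the $\ell_{H'}$ for the neighbours $H'$ of $H$. We call such a
copy \emph{adapted}. By Lemma \ref{unique} it is unique up to a scalar.

\begin{prop}\label{lattice}
There is a copy $\cL$ of $\cL_3$ in $V$ with the following properties. For every
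wall $H$ the line $\ell_H$ is a root line of $\cL$, and $\cL\cap V_H$ is adapted.
Every element of $\Pi$ is represented by an automorphism of $\cL$.
\end{prop}
\begin{proof}
Fix $H$ and $M_H$, and let $H'$ be a neighbour of $H$. The modules
$M_H\cap V_{H'}$ and $M_{H'}\cap V_H$ are copies of $\cL_1$ in $V_H\cap V_{H'}$.
They have the same root lines, namely the normals of the common neighbours of $H$
and $H'$. By Lemma \ref{unique} we can multiply $M_{H'}$ by a scalar so that
\begin{equation}\label{glue}
 M_{H'}\cap V_H=M_H\cap V_{H'} .
\end{equation}
This determines $M_{H'}$, because a scalar of absolute value 1 which preserves the
right hand side is a root of unity in $\Z[\z]$. The sum
\[
 M_H+M_{H'}=M_H\oplus(M_{H'}\cap\ell_H)
\]
is a copy of $\cL_3$.

We claim that it does not depend on $H'$. Let $H''$ be another neighbour of $H$,
with $M_{H''}$ normalized as in \eqref{glue}. Suppose first that $H'$ and $H''$
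meet. Then $M_{H'}\cap V_{H''}$ and $M_{H''}\cap V_{H'}$ differ by a scalar $u$, by
Lemma \ref{unique}. By \eqref{glue} both of them meet $V_H$ in the module
$M_H\cap V_{H'}\cap V_{H''}$, which has rank one. So $u$ is a root of unity in
$\Z[\z]$, and the two copies are equal. In particular
$M_{H'}\cap\ell_H=M_{H''}\cap\ell_H$. The general case follows, since the mirrors
in $\B_2$ have connected union.

Thus $H$ determines a copy $\cL_H=M_H+M_{H'}$ of $\cL_3$ up to a scalar. The
expression is symmetric in $H$ and $H'$, so neighbours determine the same copy up
to a scalar. By Lemma \ref{walls} (2) all walls do. Let $\cL$ be this copy. The
first two properties hold by construction. If $g\in\mathrm{U}(V)$ represents an
element of $\Pi$, then $gM_H$ is adapted to $gH$. Hence $g\cL$ is a scalar multiple
of $\cL$, and we can rescale $g$ so that $g\cL=\cL$.
\end{proof}

From now on we identify $\cL$ with $\cL_3$. Every wall is then the mirror of a root
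$r$, and the reflections in it are the powers of $\mathrm{R}_r$. By Lemma
\ref{walls} (1) we have
\begin{equation}\label{incl}
 \Pi\subset\bG_3(1-\z).
\end{equation}

\begin{lem}\label{allroots}
Every mirror in $\B_3$ is a wall. Consequently $\Pi$ is a normal subgroup of finite
index in $\bG_3$.
\end{lem}
\begin{proof}
The mirrors form a locally finite family. If some of them are not walls, these form
a $\Pi$-invariant analytic set whose image is a compact surface in $X$. This surface
meets the ample divisor $D$. So a mirror of a root $r$, which is not a wall, meets
a wall $H$ with root $r'$.

Then $r$ and $r'$ span a positive definite plane, and $|h(r,r')|<1$. The conjugate
form is definite, so all conjugates of $h(r,r')$ have absolute value at most 1.
Therefore the algebraic integer $h(r,r')$ is zero. Now $r$ is a root of the adapted
copy $\cL_3\cap V_H$, and its mirror is a wall. This is a contradiction.

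So $\Pi$ is generated by all the $\mathrm{R}_r$, and it is normal. It has finite
index because it is co-compact and $\bG_3$ is discrete.
\end{proof}

Modulo $1-\z$ the module $\cL_3$ becomes $\F_5^4$, and $h$ becomes the quadratic
form
\[
 x_1^2+x_2^2+x_3^2+3x_4^2 .
\]
Its discriminant is not a square. So its orthogonal group is
$\mathrm{O}_4^-(\F_5)$, and there are $5^3+5=130$ vectors of norm 1.

\begin{lem}\label{onto}
The reduction $\Gamma_3\to\mathrm{O}_4^-(\F_5)$ is surjective.
\end{lem}
\begin{proof}
The target is generated by the reflections in non-isotropic vectors. Let
$\hat\cL$ be the $(1-\z)$-adic completion of $\cL_3$. A lift $x\in\hat\cL$ of such
a vector has unit norm, so it defines an automorphism
$y\mapsto y-2h(y,x)h(x,x)^{-1}x$ of $\hat\cL$ with determinant $-1$. Hence the image
of $\mathrm{SU}(\hat\cL)$ contains $\mathrm{SO}_4^-(\F_5)$. Since
$\mathrm{SU}(3,1)$ is not compact, $\mathrm{SU}(\cL_3)$ is dense in
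$\mathrm{SU}(\hat\cL)$ by strong approximation \cite[Theorem 7.12]{PR}. The sign
change of $e_1$ gives the other coset.
\end{proof}

\begin{prop}\label{equal}
We have $\Pi=\bG_3(1-\z)$.
\end{prop}
\begin{proof}
By Lemma \ref{allroots} the components of $D$ correspond to the $\Pi$-orbits of
root lines. The roots of unity in $\Z[\z]$ reduce to $\pm1$. So by \eqref{incl}
reduction defines a $\Gamma_3$-equivariant map
\[
 \{\text{components of }D\}\longrightarrow
 \{\text{vectors of norm 1 in }\F_5^4\}/\pm1 .
\]
It is surjective by Lemma \ref{onto} and Witt's theorem. Both sets have 65 elements,
so it is bijective.

The finite group $\bG_3/\Pi$ acts faithfully on $X$. Let $g$ be an element of
$\bG_3(1-\z)/\Pi$. By the above bijection it preserves every component $T$ of $D$.
So it preserves each line of $T$, and therefore it is the identity on $T$. At a point
of two components its differential is the identity. As $g$ has finite order, $g=1$.
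\end{proof}

\section{Conclusion}
We can now collect the results.

\medskip
\noindent{\bf ----- The ball quotient -----}

\begin{tm}\label{main}
The quotient $\B_3/\Gamma_3(1-\z)$ is isomorphic to the small resolution $X$ of the
hypersurface \eqref{X0}. It is a smooth, simply connected, projective threefold with
\[
 K_X\cong\cO_X,\qquad h^{1,1}(X)=52,\qquad h^{2,1}(X)=0 .
\]
The mirrors map onto $65$ Del Pezzo surfaces of degree $5$, whose sum is an ample
divisor with simple normal crossings. The group
\[
 G=\bG_3/\bG_3(1-\z)\cong\mathrm{O}_4^-(\F_5)/\{\pm1\}
\]
acts faithfully on $X$, and it contains $\mathrm{PSL}_2(\F_{25})$ with index $2$.
\end{tm}
\begin{proof}
The isomorphism follows from Propositions \ref{unif} and \ref{equal}. The properties
of $X$ and $D$ other than the Hodge numbers were proved in Section 2. The description
of $G$ follows from Lemma \ref{onto}, since the scalars in $\Gamma_3$ reduce to
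$\pm1$. The group $\mathrm{O}_4^-(\F_5)$ has order $31200$, and its commutator subgroup
is the simple group $\mathrm{PSL}_2(\F_{25})$ of order $7800$ (see \cite{Ta}). This
subgroup does not contain $-1$, so it embeds in $G$ with index 2.

We have $h^{2,1}(X)=\dim\HH^1(X,\mathcal{T}_X)$, where $\mathcal{T}_X$ is the tangent
sheaf. Consider the sequence
\[
 0\to\mathcal{T}_X(-\log D)\to\mathcal{T}_X\to\bigoplus_TK_T\to0 ,
\]
in which $\HH^1(T,K_T)=0$ for each component $T$. Let $f:Z\to X$ be the Galois covering
given by a torsion free normal subgroup of finite index in $\Pi$. By the local form of
$p$, the invariant part of $f_*\mathcal{T}_Z$ is $\mathcal{T}_X(-\log D)$. By the
theorem of Calabi and Vesentini \cite{CV}, a compact ball quotient manifold of dimension
at least 2 has $\HH^1(Z,\mathcal{T}_Z)=0$. So $h^{2,1}(X)=0$. The Euler number is
$2(h^{1,1}-h^{2,1})=104$, which gives $h^{1,1}(X)=52$.
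\end{proof}

\medskip
\noindent{\bf ----- The free quotient of order 13 -----}

\begin{tm}\label{thirteen}
The group $\mathrm{PSL}_2(\F_{25})$ contains a subgroup $C$ of order $13$, and $C$ acts
freely on $X$. The quotient $Y=X/C$ is a smooth projective threefold with
\begin{gather*}
 K_Y\cong\cO_Y,\qquad \HH^1(Y,\cO_Y)=\HH^2(Y,\cO_Y)=0,\\
 \pi_1(Y)\cong\Z/13\Z,\qquad h^{1,1}(Y)=4,\qquad h^{2,1}(Y)=0 .
\end{gather*}
\end{tm}
\begin{proof}
Since $7800=13\cdot600$, the subgroup $C$ exists. Suppose that a non-trivial element of
$C$ fixes a point of $X$. Then it is the class of a matrix $g\in\Gamma_3$ which fixes a
point of $\B_3$. The stabilizer of a point is finite, so $g$ has finite order, and this
order is divisible by 13. Hence a power of $g$ has a primitive 13-th root of unity as an
eigenvalue. But this number has degree 12 over $\Q(\z)$, and $g$ is a $4\times4$ matrix
over $\Q(\z)$. So the action is free.

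Thus $Y$ is smooth and projective, and $\pi_1(Y)\cong C$ because $X$ is simply connected.
The perfect group $\mathrm{PSL}_2(\F_{25})$ acts trivially on the line $\HH^0(X,K_X)$, so
the nowhere vanishing 3-form descends to $Y$. The Hodge groups of $Y$ are the invariant
parts of those of $X$, which gives the vanishing statements. The Euler number of $Y$ is
$104/13=8$, and therefore $h^{1,1}(Y)=4$.
\end{proof}

\begin{rem}
The following observation is not used in the proofs. The modular form attached to
Schoen's threefold (see \cite{HKS}) is
\[
 \eta(\tau)^4\eta(5\tau)^4=\sum a_nq^n=q-4q^2+2q^3+8q^4-5q^5-8q^6+6q^7+\cdots .
\]
If the divisors and the action of $C$ are defined over $\F_p$ and the action remains free,
the number of points $1+52(p+p^2)+p^3-a_p$ must be divisible by $13$. This agrees with the
Eisenstein congruence $a_p\equiv1+p^3 \bmod 13$ of this form.
\end{rem}

\medskip
\noindent{\bf ----- The equation by theta constants -----}

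Let $\varTheta:\B_2\to\mathbb{P}^{11}$ be Koike's map, whose coordinates are the fifth powers
of the twelve theta constants. It induces an embedding of $S$, and
$\Theta_{(3,3,7)}^5/\Theta_{(1,1,9)}^5$ is a non-zero constant multiple of $a/b$
\cite[Theorem 6.1]{Ko}.

\begin{tm}\label{theta}
There are holomorphic maps $\Psi_1,\Psi_2:\B_3\to\B_2$, equivariant for homomorphisms
$\bG_3(1-\z)\to\bG_2(1-\z)$, with the following properties. Each of them restricts to an
isomorphism on some mirror. The map $(\varTheta\circ\Psi_1,\varTheta\circ\Psi_2)$ induces the
resolution $\nu$ of the hypersurface
\[
 \Theta_{(3,3,7)}(\eta)^5\,\Theta_{(1,1,9)}(\eta')^5=
 \Theta_{(1,1,9)}(\eta)^5\,\Theta_{(3,3,7)}(\eta')^5
\]
in $S\times S$.
\end{tm}
\begin{proof}
Let $f:X\to S$ be the first projection. As in the proof of Proposition \ref{ample}, the
preimage of $A\cup B$ lies in $D$. So $f$ induces a homomorphism
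\[
 \pi_1(X-D)\longrightarrow\pi_1(S-(A\cup B))\longrightarrow\bG_2(1-\z).
\]
A small loop around a component of $D$ goes into the stabilizer of a point of $\B_2$, which
has exponent dividing 5. Hence the homomorphism factors through $\Pi$. So $f\circ p$ lifts to
an equivariant map $\Psi_1$ from the complement of the mirrors to $\B_2$. This map is bounded,
and it extends to $\B_3$. On the component $S\times p_i$ the map $f$ is an isomorphism of
orbifolds, so $\Psi_1$ is an isomorphism on a mirror above it. The second projection gives
$\Psi_2$. The displayed equation is \eqref{X0}.
\end{proof}

\begin{rem}
The maps $\Psi_i$ give surjections from a compact 3-dimensional ball quotient onto a
2-dimensional one. The existence of such a surjection was a problem of Siu, first solved in
\cite{DeM}. We have no explicit formula for the $\Psi_i$, so Theorem \ref{theta} does not express
the coordinates of $X$ as theta constants in the variables of $\B_3$.
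\end{rem}

\medskip
\noindent{\bf ----- The graded ring of automorphic forms -----}

Let $\mathcal{A}_k$ be the space of holomorphic functions on the cone of negative vectors in
$\C^{3,1}$ which are homogeneous of degree $-k$ and invariant under $\Gamma_3(1-\z)$.

\begin{tm}
We have $\mathcal{A}_k=0$ unless $5$ divides $k$, and
\[
 \bigoplus_{m\ge0}\mathcal{A}_{5m}\cong\bigoplus_{m\ge0}\HH^0(X,\cO_X(mD)),\qquad
 \dim\mathcal{A}_{5m}=\frac{65\,m\,(5m^2+1)}{6}\quad(m\ge1).
\]
\end{tm}
\begin{proof}
The first assertion holds because the scalar $\z$ belongs to $\Gamma_3(1-\z)$. Let $\mathcal{H}$
be the tautological line bundle on $\B_3$, whose $k$-th power has the homogeneous functions of
degree $-k$ as its sections. The stabilizer of a point in $\Gamma_3(1-\z)$ is generated by the
scalar $\z$ and by reflections $\mathrm{R}_r$, so it acts trivially on the fibre of
$\mathcal{H}^5$. Hence $\mathcal{H}^5$ descends to a line bundle $\mathcal{N}$ on $X$, and
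$\mathcal{A}_{5m}=\HH^0(X,\mathcal{N}^m)$.

The canonical bundle of $\B_3$ is $\mathcal{H}^4$, up to a character of finite order. So
$\frac45\mathcal{N}$ is numerically equivalent to $K_X+\frac45D=\frac45D$. As $X$ is simply
connected, $\mathcal{N}\cong\cO_X(D)$. We have $D^3=325$, and $c_2(X)\cdot D=130$ by \eqref{c2}.
The Kodaira vanishing theorem and the Riemann--Roch theorem give
\[
 \dim\mathcal{A}_{5m}=\frac{325}{6}m^3+\frac{130}{12}m . \qedhere
\]
\end{proof}

\end{document}
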